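\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\om}{\omega}
\newcommand{\oi}{\omega_{\rm in}}
\newcommand{\ow}{\omega_{\rm wall}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\Ai}{\operatorname{Ai}}

\title{On the velocity at infinity produced by Leray's method for the steady Navier--Stokes equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Leray's method of invading domains can fail in two dimensions. For smooth compactly supported forces we construct steady flows which vanish on the boundaries of expanding, asymptotically concentric disks, and which converge to a flow with non-zero velocity at infinity.
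\end{abstract}

\section{Introduction}

Let $f$ be a smooth compactly supported force in the plane. We are interested in the steady Navier--Stokes equations
\begin{equation}\label{nse}
-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \div u=0
\end{equation}
in $\R^2$, with the condition $u(x)\to u_\infty$ as $|x|\to\infty$. The classical approach to such problems for large data is the method of invading domains, introduced by Leray \cite{Leray} in 1933. One exhausts the plane by bounded domains $D_j$, solves
\begin{equation}\label{approx}
\eqref{nse}\ \text{ in } D_j,\qquad u_j=u_\infty\ \text{ on }\partial D_j,
\end{equation}
and lets $j\to\infty$. In three dimensions a bound for the Dirichlet integrals guarantees that the limit inherits the condition at infinity. In two dimensions it does not, and it has been an open question since Leray's paper whether the equations make up for this. For \eqref{nse} it is question (c) in \cite[Section 1.1]{GKR}, where the $D_j$ are concentric disks.

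We show that for general exhaustions the answer is negative, even when the $D_j$ are disks whose centers are at distance $o(R_j)$ from the origin, $R_j$ being the radii. We also compute the velocity which is attained instead of the prescribed one.

\begin{Theorem}\label{main}
Let $f_0\in C_c^\infty(\R^2;\R^2)$ with $F=\int f_0\ne0$, and let $\mathcal K$ be a compact subset of the punctured circle
\begin{equation}\label{circle}
\{u_*\in\R^2\setminus\{0\}:\ F\cdot u_*=4\pi|u_*|^2\}.
\end{equation}
There is $W_0$ such that the following holds for $W\ge W_0$ and $f(x)=W^{-2}f_0(x/W)$. For each $u_*\in\mathcal K$ there are increasing disks $D_j=B_{R_j}(x_j)$ with
\[
R_j\to\infty,\qquad |x_j|\le CR_j^{4/5},
\]
and smooth solutions $u_j$ of \eqref{approx} with $u_\infty=0$, such that
\[
\sup_j\big(\|u_j\|_{L^\infty(D_j)}+\|\nabla u_j\|_{L^2(D_j)}\big)<\infty
\]
and $u_j$ converges in $C^\infty_{\rm loc}$ to a solution $u$ of \eqref{nse} in $\R^2$ with
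\begin{equation}\label{wrong}
u(x)\to u_*\ne0\qquad\text{as }|x|\to\infty .
\end{equation}
\end{Theorem}

In particular, a single force can lead to a continuum of different velocities at infinity, one of which is $F/4\pi$.

\begin{Remark}\label{concentric}
The restriction of $u_j$ to the largest disk in $D_j$ centered at the origin has boundary values of size $O(R_j^{-2/5})$, see \eqref{O1}. Hence the scheme with concentric disks can fail if its boundary condition is perturbed by this amount. We do not settle the case of exactly concentric disks with exactly zero boundary values, see Remark~\ref{last}.
\end{Remark}

As far as we know, all earlier results go in the positive direction. Gilbarg and Weinberger \cite{GW} and Amick \cite{Amick} began the study of plane solutions with finite Dirichlet integral near infinity. Korobkov, Pileckas and Russo \cite{KPR} proved that each of them tends to some constant. For the flow past an obstacle, Korobkov and Ren \cite{KR} showed that Leray's method gives the right constant at small Reynolds numbers. For \eqref{nse}, Guillod, Korobkov and Ren \cite{GKR} proved uniform bounds in concentric disks for all forces. They identified the constant when $u_\infty$ is large compared with $f$, and when $u_\infty=0$ and $\int f=0$. Theorem~\ref{main} concerns the case $u_\infty=0$, $\int f\neq0$, which they left open. We refer to \cite{Galdi,KZ} for further background.

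Our starting point is an idea of Korolev and \v Sver\'ak \cite{KS}. To find the far field of a three-dimensional flow, they choose from a family of explicit solutions the one which carries the same conserved flux, and show that the rest is a perturbation. In their case the flux is that of momentum, and the family is Landau's. We use the flux of angular momentum and the family of Rankine vortices. A tangential force $F$ applied at distance $d$ from the center of a disk has torque $|F|d$. The vortex which carries this torque to the wall has circulation $|F|d/2$. If its core has radius $d$, the force sits on the edge of the core, where the speed is $|F|/4\pi$. This speed does not depend on $d$, and as $d\to\infty$ it becomes the velocity at infinity. Relation \eqref{circle} says that the power of the force equals the dissipation in the vortex.

The Reynolds number of the vortex is of order $d$, so the contraction argument of \cite{KS} is not available. We use degree theory instead, and show that a solution which is moderately close to the vortex must be very close to it. The delicate point is that the vortex can be translated at very little cost. Its position is fixed by the other conserved flux, that of momentum, through a thin layer at the wall.

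Section~\ref{prelim} contains two lemmata on general plane flows. In Section~\ref{vortex} we describe the vortex and the linear theory of its wall layer. The theorem is proved in Section~\ref{pert}.

\section{Preliminaries}\label{prelim}

We identify $\R^2$ with $\C$ and write $z\times g=\operatorname{Im}(\bar zg)$. For a solution of \eqref{nse} with a force $g$ we use the stream function $\psi$ and the vorticity $\om$, so that $u=i\nabla\psi$, $\om=\Delta\psi$ and
\begin{equation}\label{vort}
u\cdot\nabla\om=\Delta\om+\operatorname{curl}g .
\end{equation}
Both $\psi$ and $p$ are always single-valued. Where $g=0$, the function $H=p+\frac12|u|^2$ satisfies
\begin{equation}\label{bern}
\nabla H=\om\nabla\psi+i\nabla\om .
\end{equation}
Positive constants $c,C$ may change from line to line, and $a\lesssim b$ means $a\le Cb$.

The first lemma is a quantitative form of the Prandtl--Batchelor principle \cite{Batchelor}. The use of \eqref{bern} on level curves of $\om$ goes back to \cite{Amick}.

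\begin{Lemma}\label{PB}
Consider a smooth solution with $g=0$ in a closed annular region foliated by regular closed streamlines $\{\psi=\tau\}$, $|\tau-\tau_0|\le2T$, on each of which $\oint|u|\,ds\le\Lambda$. Let $A_a$ be the part where $|\psi-\tau_0|\le a$. Then
\[
\osc_{A_T}\om\le2e^{-cT/\sqrt\Lambda}\osc_{A_{2T}}\om .
\]
\end{Lemma}

\begin{proof}
Let $O(a)=\osc_{A_a}\om$. It is enough to show that
\begin{equation}\label{step}
O(a)\le C\sqrt\Lambda\,h^{-1}O(a+2h),
\end{equation}
since this can be iterated with $h=2C\sqrt\Lambda$. Test \eqref{vort} with $\chi(\psi)^2(\om-\kappa)$, where $\chi$ is a cut-off function and $\kappa$ is a value taken by $\om$ in $A_a$. The transport term vanishes, and the coarea formula gives
\begin{equation}\label{cacc}
\int_{A_{a+h}}|\nabla\om|^2\lesssim O(a+2h)^2\Lambda/h .
\end{equation}

Assume $O(a)>0$. By \eqref{bern}, we have $d(H-\om\psi)=\pm|\nabla\om|\,ds$ along a regular level curve of $\om$, so such a curve cannot be closed. Choose three regular values taken in $A_a$, with mutual distances at least $O(a)/3$. The corresponding curves leave $A_{a+h}$, and two of them cross the same component of $A_{a+h}\setminus A_a$. Let their values be $\kappa$ and $\kappa+\sigma$, $\sigma>0$, and let $S$ be a part of this component bounded by two crossing arcs.

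Let $\chi(\psi)$ and $\beta(\om)$ be the tent functions of height one over the range of $\psi$ in $S$ and over $[\kappa,\kappa+\sigma]$. Their product vanishes on $\partial S$. If $B'=\beta$, then $\chi\beta\,u\cdot\nabla\om=\div(\chi(\psi)B(\om)u)$, and the flux of $\chi(\psi)u$ through each arc is $\pm h/2$. Hence
\[
\frac{h\sigma}4=\Big|\int_S\chi\beta\,u\cdot\nabla\om\Big|
=\Big|\int_S\nabla\om\cdot\nabla(\chi\beta)\Big|
\lesssim\frac{\|\nabla\om\|_{L^2(S)}^2}{\sigma}+\Big(\frac\Lambda h\Big)^{1/2}\|\nabla\om\|_{L^2(S)} .
\]
Together with \eqref{cacc} this gives \eqref{step}.
\end{proof}

The second lemma recovers pointwise values of the velocity from its large-scale limit. It uses the equation for the direction of the flow, which was exploited for the Euler equations by Hamel and Nadirashvili \cite{HN}.

\begin{Lemma}\label{point}
Consider a sequence of smooth solutions in disks $B_\rho$ with $\rho\to\infty$. Assume that, for a fixed $M$ and a fixed unit vector $e$,
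\[
M^{-1}\le u\cdot e\le|u|\le M,\qquad
\|\nabla u\|_{L^2}+\big\||\nabla\om|+|g|\big\|_{L^{3/2}\cap L^2}\le M .
\]
Assume also that $\nabla\om\to0$ in $L^2_{\rm loc}(\R^2)$ and that $u(\rho\,\cdot)\to U$ in $L^1(B_1)$, with $U$ continuous. Then $u(0)\to U(0)$.
\end{Lemma}

\begin{proof}
Write $u=|u|e^{i\theta}$. Since $\div u=0$, we have $|u\cdot\nabla u|=|u|^2|\nabla\theta|$ and
\[
\div(|u|^2\nabla\theta)=u\cdot\nabla\om=\div(\nabla\om-ig).
\]
Let $\theta_1$ solve this linear equation in $B_\rho$ with zero boundary values, and let $\theta_2=\theta-\theta_1$. Both gradients are bounded in $L^2$. By Meyers' global and interior estimates \cite{Meyers}, there are exponents $\frac32<q_1<2<q_2$, depending only on $M$, such that
\[
\|\nabla\theta_1\|_{L^{q_1}(B_\rho)}\lesssim1,\qquad
\|\nabla\theta_2\|_{L^{q_2}(B_{\rho/2})}\lesssim\rho^{2/q_2-1}.
\]
We use the bi-Lipschitz coordinates $(x\cdot e,\psi-\psi(0))$. The derivative of $u$ in the first coordinate is $O(|\nabla\theta|)$, and in the second it is $O(|\nabla u|)$. For $1\le\ell\le c\rho$ let $u_\ell$ be the mean of $u$ over the centered rectangle with sides $\ell$ and $\kappa\ell$, where $\kappa=\ell^{-\gamma}+(\ell/\rho)^\gamma$. For small $\gamma>0$, the inequalities of Poincar\'e and H\"older give
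\[
|u_\ell-u_{2\ell}|\lesssim\kappa^{-\frac1{q_1}}\ell^{1-\frac2{q_1}}+\kappa^{-\frac1{q_2}}(\ell/\rho)^{1-\frac2{q_2}}+\kappa^{\frac12}
\lesssim\ell^{-\gamma/2}+(\ell/\rho)^{\gamma/2}.
\]
The same bound holds with $2\ell$ replaced by any number in $[\ell,2\ell]$. Summing, we obtain $|u_\ell-u_{\ve\rho}|\lesssim\ell^{-\gamma/2}+\ve^{\gamma/2}$.

Fix $\ell$ and $\ve$. As $\Delta u=i\nabla\om\to0$ in $L^2_{\rm loc}$, subsequences of $u$ converge locally uniformly to bounded harmonic fields, which are constant. Thus $u(0)-u_\ell\to0$. The rectangle defining $u_{\ve\rho}$ has area at least $c(\ve)\rho^2$, so $\limsup|u_{\ve\rho}-U(0)|\le\osc_{B_{C\ve}}U$. We conclude by letting $\ell\to\infty$ and $\ve\to0$.
\end{proof}

We will also use the following known facts.
\begin{enumerate}
\item[(A)] \emph{Saint-Venant's inequality} (see \cite{Talenti,GPSY}). If $K$ is a bounded Lipschitz domain, $-\Delta v=1$ in $K$ and $v=0$ on $\partial K$, then $\int_Kv\le|K|^2/8\pi$, with equality only for disks.
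\item[(B)] \emph{The integrated Airy function} (see \cite{Romanov,CLWZ}). For $\operatorname{Im}z\le0$, the function $A_0(z)=\int_{e^{i\pi/6}z}^\infty\Ai(t)\,dt$ does not vanish, and $\operatorname{Re}(A_0'/A_0)<0$.
\item[(C)] \emph{Degree and circle symmetry} (see \cite{IV}). Let $S^1$ act continuously by linear isometries on a Banach space $E$, with fixed subspace $E_0$. Let $\cO\subset E$ be bounded, open and invariant, and let $\mathcal T:\overline\cO\to E$ be compact and equivariant, with no fixed point on $\partial\cO$. Then the Leray--Schauder degree of $I-\mathcal T$ in $\cO$ equals that of its restriction to $\cO\cap E_0$.
\end{enumerate}

\section{The Rankine Vortex}\label{vortex}

Let $d$ be large, and set
\[
R=d^{5/4},\qquad \delta=d^{-1/3},\qquad L=\log d,\qquad D=B_R(0).
\]
The Rankine vortex in $D$ with core radius $d$ is
\begin{equation}\label{V}
V(z)=iz\Big(\min\Big\{\frac1d,\frac d{|z|^2}\Big\}-\frac d{R^2}\Big).
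\end{equation}
It vanishes on $\partial D$, and its vorticity is $\frac2d\mathbf 1_{B_d}-\frac{2d}{R^2}$. It solves \eqref{nse} with a tangential force of density $2/d$ on the circle $|z|=d$. The torque of this force is $4\pi d$. At the point $z=d$ the velocity tends to $i$ as $d\to\infty$.

We write $z=Rre^{i\vt}$. If $u$ is any solution in $D$ which vanishes on $\partial D$, with a force $g$ supported inside $D$, the conservation of momentum and of angular momentum gives
\begin{equation}\label{flux}
\int_Dg=iR\int_0^{2\pi}(\partial_r\om-\om)\big|_{r=1}e^{i\vt}d\vt,\qquad
\int_Dz\times g=-R^2\int_0^{2\pi}\om\big|_{r=1}d\vt .
\end{equation}
Here we used that, on the wall, the normal derivative of $u$ is $i\om e^{i\vt}$ and $\partial_\vt p=\partial_r\om$.

Near the wall we put $r=1-\delta Y$ with $0\le Y\le L$, and denote $\partial_Y$ by a prime. Let $\frac12\le A\le2$. The linearization of \eqref{vort} at $AV$ acts on the Fourier mode $e^{in\vt}$, up to a factor, as
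\[
\cL_nw=-(rw')'+\Big(\frac{\delta^2n^2}r+inq\Big)w,\qquad
q=\frac A\delta\Big(\frac1r-r\Big)=2AY(1+O(\delta L)).
\]
For $n\ne0$ we let $\lambda_n=|n|^{1/3}+\delta|n|$ and
\[
|w|_n^2=\int_0^L\big(|w'|^2+(\lambda_n^2+|n|Y)|w|^2\big)\,dY .
\]
We denote by $|\cdot|_n^*$ the dual norm, taken over test functions vanishing at $Y=L$. We also set $|w|_0=\|w'\|_{L^2}$. For $n\neq0$,
\begin{equation}\label{elem}
\begin{gathered}
\|w\|_{L^\infty}\lesssim|w|_n,\qquad
\|w\|_{L^1}\lesssim L^{1/2}|n|^{-1/2}|w|_n,\\
\int_0^L|w|\,r^{|n|}dY\lesssim L^{1/2}\lambda_n^{-3/2}|w|_n .
\end{gathered}
\end{equation}
Indeed, $|n|/\lambda_n^2\le\delta^{-1/2}$, so that $\int_0^L(\lambda_n^2+|n|Y)^{-1}dY\lesssim L/|n|$. This gives the second bound, and the third when $\delta|n|\le|n|^{1/3}$. Otherwise we use $r^{|n|}\le e^{-\delta|n|Y}$.

The vorticity satisfies no boundary condition at the wall. The no-slip condition prescribes one of its moments instead, and the next lemma is adapted to this. The splitting in its proof follows the analysis of Couette flow in \cite{Romanov,CLWZ}.

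\begin{Lemma}\label{wall}
Let $d$ be large and $n\ge1$. Suppose that $\cL_nw=N$ on $(0,L)$ and $w(L)=0$, and let $\mu=\int_0^Lw\,r^{n+1}dY$. Then, uniformly in $d$, $n$ and $A$,
\begin{equation}\label{wall1}
|w|_n\lesssim n^{3/2}|\mu|+L^{1/2}|N|_n^* .
\end{equation}
For $n=1$ we also have
\begin{equation}\label{wall2}
|\mu|\lesssim|w'(0)|+L^{1/2}|N|_1^* .
\end{equation}
\end{Lemma}

\begin{proof}
Let $\mathcal B$ be the sesquilinear form of $\cL_n$. If $\zeta(L)=0$, then by scaling $n^{2/3}\|\zeta\|_2^2\lesssim\|\zeta'\|_2^2+n\|Y^{1/2}\zeta\|_2^2$. Hence
\[
(\operatorname{Re}+\operatorname{Im})\,\mathcal B(\zeta,\zeta)\ge c|\zeta|_n^2 .
\]
Thus $w=\tilde w+\beta e$, where $\tilde w\in H_0^1(0,L)$ satisfies $|\tilde w|_n\lesssim|N|_n^*$, and $\cL_ne=0$, $e(0)=1$, $e(L)=0$. Testing the last equation with $\exp(2c\lambda_nY)\,(e-(1-\lambda_nY)_+)$ for a small $c$, we get
\begin{equation}\label{agmon}
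|\exp(c\lambda_nY)\,e|_n\lesssim\lambda_n^{1/2}.
\end{equation}

We claim that
\begin{equation}\label{nondeg}
\lambda_n\Big|\int_0^Le\,r^{n+1}dY\Big|\ge c .
\end{equation}
Take any sequence of parameters with $d\to\infty$, and put $\xi=\lambda_nY$. Along a subsequence, $\delta n/\lambda_n\to k$ and $2An/\lambda_n^3\to\gamma$, with $(k,\gamma)\neq(0,0)$. By \eqref{agmon}, $e$ converges to the decaying solution of $e_{\xi\xi}=(k^2+i\gamma\xi)e$, $e(0)=1$, and the left side of \eqref{nondeg} converges to $|J|$, where $J=\int_0^\infty e(\xi)\exp(-k\xi)\,d\xi$. If $\gamma=0$, then $J=\frac12$. If $\gamma>0$, then $P(\xi)=\int_\xi^\infty e$ is a non-zero multiple of $A_0(\gamma^{1/3}\xi-ik^2\gamma^{-2/3})$. By (B), $|P|$ is strictly decreasing, and therefore
\[
J=P(0)-k\int_0^\infty P(\xi)\exp(-k\xi)\,d\xi\ne0 .
\]
This proves \eqref{nondeg}.

By \eqref{nondeg} and \eqref{elem}, $|\beta|\lesssim\lambda_n|\mu|+L^{1/2}\lambda_n^{-1/2}|N|_n^*$, and \eqref{wall1} follows. For $n=1$ we test the equation for $w$ with $e$:
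\[
\beta\,\mathcal B(e,e)=\int_0^LN\bar e\,dY-\mathcal B(\tilde w,e)-w'(0).
\]
As $|e|_1$ is comparable to one, $|\beta|\lesssim|w'(0)|+|N|_1^*$. With \eqref{agmon} and \eqref{elem} this gives \eqref{wall2}.
\end{proof}

\section{Perturbation Analysis}\label{pert}

By a rotation and the scaling symmetry we may assume that $u_*=i$. Then $\operatorname{Im}F=4\pi$, and $f_0$ ranges over a bounded subset of $C_c^\infty$ determined by $\mathcal K$. Our estimates are uniform on this subset.

We keep the disk $D$ fixed and treat the position of the force as an unknown. The force is placed at $z_0=b+d$, where $b\in\C$ is the center of the vortex. We define this center by
\begin{equation}\label{center}
\int_D\chi(|z-b|/d)\,(z-b)\,\om\,dx=0,
\end{equation}
where $\chi$ is a smooth cut-off function, equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$.

To compute a degree we deform the force into one which is spread along a streamline. Normalize $\psi=0$ on $\partial D$, and fix $0\le\varrho\in C_c^\infty(-1,1)$ with $\int\varrho=1$. For $0\le s\le2$ let
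\begin{equation}\label{gs}
g_s=(1-s)_+\,f(z-z_0)+\min\{s,1\}\,\frac2d\,\varrho(\psi-t)\,u .
\end{equation}
Here $t=\psi(z_0)$ for $s\le1$, and $t=(2-s)\psi(z_0)+(s-1)\bar\psi$ for $s\ge1$, with $\bar\psi$ the mean of $\psi$ over $|z|=d$. By a solution of problem $(P_s)$ we mean a pair $(u,b)$ such that $u$ solves \eqref{nse} in $D$ with the force $g_s$, $u=0$ on $\partial D$, and \eqref{center} holds.

Let $\eta>0$ be a small absolute constant. Let $\hat\om_n(Y)$ be the Fourier coefficients of $R^2\om/d$ in the wall layer, and write $\langle n\rangle=1+|n|$. We look for solutions with
\begin{align}
|u-V|&\le m(z):=\eta\min\Big\{1,\frac d{|z|}\Big\}(1-r)+\frac{\delta d}R\quad\text{in }\overline D,\label{O1}\\
|b|&\le\delta R\,d^{-1/16},\label{O2}\\
\cN(u)&:=\sum_{n\in\mathbb Z}\langle n\rangle^{1/2}|\hat\om_n|_n\le d^{-1/32}.\label{O3}
\end{align}
Note that \eqref{O2} implies $b=o(d)$. The main point is that these inequalities improve themselves.

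\begin{Lemma}\label{improve}
Consider a sequence of solutions of $(P_s)$ satisfying \eqref{O1}--\eqref{O3}, with $s\in[0,2]$, $W\ge1$ and $d/W\to\infty$. Then
\begin{equation}\label{better}
|b|\lesssim\delta R\,d^{-1/12},\qquad\cN(u)\lesssim d^{-1/16},
\end{equation}
and $|u(z)-V(z)|/m(z)\to0$ for every sequence of points $z\in\overline D$ such that $W+|z-z_0|\to\infty$.
\end{Lemma}

\begin{proof}
We pass to subsequences freely.

\medskip\noindent\emph{Step 1: the vorticity is almost piecewise constant.}
In the region $|z|\ge d/4$, $1-r\ge\delta/\eta$, condition \eqref{O1} gives $|u-V|\le C\eta|V|$. So $\psi$ increases along rays there, and its level curves are graphs over $\vt$. Moreover,
\[
\frac{\psi(dz)-t}d=O(\eta)+\begin{cases}\frac12(|z|^2-1),&|z|\le1,\\ \log|z|,&1\le|z|\le6,\end{cases}
\]
and $-\psi$ is comparable to $d(1-r)^2$ for $\delta/\eta\le1-r\le\frac12$. The force is supported in $\{|\psi-t|\le CW\}$. Its second part is $O(1/d)$ on a set of area $O(d)$. Thus $\|g_s\|_{L^1\cap L^\infty}\lesssim1$, and the energy identity gives
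\begin{equation}\label{energy}
\|u\|_{L^\infty}+\|\nabla u\|_{L^2}\lesssim1 .
\end{equation}
By the regularity theory for the Stokes system, each $C^k$ norm of $u$ is bounded by a power of $d$. We call a function \emph{negligible} if it is $O(d^{-N})$ for every $N$, together with all its derivatives.

Fix $0<\ve\le\frac1{10}$. Consider the levels $\tau$ with $t+\ve d\le\tau\le-cd\delta^2L^2$, and also the level $\tau=t-\ve d$. Around each of them Lemma~\ref{PB} applies with
\[
T=\tfrac14\min\{\ve d,|\tau|\},\qquad\Lambda=C\min\{d,(d|\tau|)^{1/2}\}.
\]
We have $T^2/\Lambda\ge cL^3$, so the oscillation of $\om$ is $O(d^{-N})$ for every $N$. Adding up these oscillations and interpolating, we find a constant $\om_*$ such that $\om-\om_*$ is negligible in
\[
\{\psi\ge t+\ve d,\ 1-r\ge\delta L/2\}\supset\{|z|\ge2d,\ 1-r\ge\delta L/2\}.
\]
By the maximum principle, $\om$ is also constant up to $O(d^{-N})$ in $\{\psi\le t-\ve d\}$. Up to a negligible function,
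\begin{equation}\label{split}
\begin{gathered}
\om=\om_*+\oi+\ow,\\
\oi=\chi(|z-b|/d)(\om-\om_*),\qquad \ow=\chi(4Y/L)(\om-\om_*).
\end{gathered}
\end{equation}
Write $\om_*=-2Ad/R^2$ and $\Gamma=\int\oi$. Comparing the circulations of $u$ and $V$ on $r=\frac14$ and $r=\frac12$, we get $A=1+O(\eta)$ and $\Gamma=2\pi d(1+O(\eta))$. By \eqref{energy}, $\|\oi\|_{L^1}\lesssim d$.

Below we omit negligible terms. In the $n$-th Fourier mode they contribute $O(d^{-N}\langle n\rangle^{-N})$, which affects none of the estimates.

\medskip\noindent\emph{Step 2: the wall layer.}
Let $w=R^2\ow/d=\sum w_n(Y)e^{in\vt}$, and for $n\ge1$ let
\[
a_n=\frac1d\int\oi\,(\bar z/R)^n dx,\qquad a_{-n}=\overline{a_n},\qquad a_0=0 .
\]
Then $|a_n|\lesssim(5d/R)^{|n|}$, and $a_1=\Gamma\bar b/(dR)$ by \eqref{center}. Put $\alpha_n=n^22^{|n|}|a_n|/\delta$. By \eqref{O2},
\begin{equation}\label{alpha}
\alpha:=\sum\langle n\rangle^{1/2}\alpha_n\lesssim\frac{|b|}{\delta R}+\frac{d^2}{\delta R^2}\lesssim d^{-1/16}.
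\end{equation}
Since $\psi\in H_0^2(D)$, the vorticity is orthogonal to all harmonic functions. Testing with $\bar z^n$ gives
\begin{equation}\label{moment}
\int_0^Lw_nr^{n+1}dY=-\frac{a_n}{2\pi\delta},\qquad n\ge1 .
\end{equation}

For $\frac12\le r\le1$ write $\psi=d\big(A(\log r-\frac12(r^2-1))+\phi\big)$. Then $\phi=\partial_r\phi=0$ at $r=1$, and $\Delta\phi=w$ in the variable $z/R$. As $\psi$ is the Newtonian potential of $\om$, we have for $n\geq1$
\[
\phi_n(r)=-\frac1{2n}\int\Big(\frac{\min\{r,\tilde r\}}{\max\{r,\tilde r\}}\Big)^{n}w_n\,\tilde r\,d\tilde r-\frac{a_n}{4\pi n}\,r^{-n}.
\]
Consequently
\begin{equation}\label{phi}
\begin{aligned}
|\partial_r\phi_n|+|n\phi_n|&\lesssim\delta\|w_n\|_{L^1(dY)}+2^{|n|}|a_n|,\\
|\partial_r^2\phi_n|&\lesssim\|w_n\|_{L^\infty}+|n|2^{|n|}|a_n| .
\end{aligned}
\end{equation}
The same bounds hold for $n=0$, by integration from the wall. Let $\Phi=\phi/\delta^2$ and $X_n=|w_n|_n$. From \eqref{elem}, \eqref{phi} and $\Phi_n(0)=\Phi_n'(0)=0$ we obtain
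\begin{equation}\label{Phi}
|\Phi_n'|+|n|^{1/2}|\Phi_n|\lesssim L^{1/2}\,Y\,(X_n+\alpha_n).
\end{equation}

In the layer, equation \eqref{vort} reads
\[
\cL_nw_n=N_n:=\sum_{k+l=n}\big(il\,\Phi_k'w_l-ik\,\Phi_kw_l'\big).
\]
If $n\ne0$ and $|\zeta|_n\le1$, then $\|Y^{1/2}\zeta\|_2\le|n|^{-1/2}$. We also have $|l|\,\|Y^{1/2}w_l\|_2\le|l|^{1/2}X_l$ and $\|Y^{1/2}w_l'\|_2\le L^{1/2}X_l$. Hence \eqref{Phi} gives
\begin{equation}\label{N}
|n|^{1/2}|N_n|_n^*\lesssim L\sum_{k+l=n}\langle k\rangle^{1/2}(X_k+\alpha_k)\,\langle l\rangle^{1/2}X_l .
\end{equation}
Let $X=\sum\langle n\rangle^{1/2}X_n$, which equals $\cN(u)$ up to a negligible amount. For $n=0$ the equation integrates to $rw_0'=\sum_kik\,\Phi_kw_{-k}$, so that $X_0\lesssim L^{3/2}(X+\alpha)X$. Combining this with \eqref{wall1}, \eqref{moment} and \eqref{N}, we get
\[
X\lesssim\alpha+L^{3/2}(X+\alpha)X .
\]
By \eqref{O3} and \eqref{alpha} the last term can be absorbed. Thus $X\lesssim d^{-1/16}$.

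\medskip\noindent\emph{Step 3: the momentum flux fixes the center.}
The first identity in \eqref{flux} gives
\[
|\delta^{-1}w_1'(0)+w_1(0)|=\frac R{2\pi d}\Big|\int g_s\Big|\lesssim\frac Rd .
\]
Hence $|w_1'(0)|\lesssim\delta R/d=d^{-1/12}$. By \eqref{moment}, \eqref{wall2} and \eqref{N},
\[
\frac{|b|}{\delta R}\lesssim\frac{|a_1|}\delta\lesssim d^{-1/12}+L^{3/2}d^{-1/8}\lesssim d^{-1/12}.
\]
This proves \eqref{better}.

\medskip\noindent\emph{Step 4: the core is a disk, and the torque fixes its strength.}
Let $\mathcal G$ denote the Biot--Savart kernel of the plane. By \eqref{split} and Step~2,
\begin{equation}\label{BS}
u=\mathcal G*\oi-\frac{iAd}{R^2}z+o\Big(\frac dR\Big)\qquad\text{for }|z|\le R/2 .
\end{equation}
The functions $d\,\oi(d\,\cdot)$ converge weakly in $L^2$ to some $\Omega$, and $(\psi(d\,\cdot)-t)/d$ converges locally uniformly to some $\Psi$. By \eqref{BS}, $\Psi$ is the Newtonian potential of $\Omega$ plus a constant. By Step~1, $K=\{\Psi<0\}$ is a bounded star-shaped Lipschitz domain with boundary $\{\Psi=0\}$. As $\ve$ in Step~1 was arbitrary, $\Omega=\Omega_0\mathbf 1_K$ for a constant $\Omega_0$, and $\Omega_0|K|=\lim\Gamma/d>0$.

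We show that $K$ is a disk by the argument of \cite{GPSY}. Symmetrization of the Newtonian kernel and an integration by parts give
\[
\frac{\Omega_0^2|K|^2}{4\pi}=\int\Omega\;x\cdot\nabla\Psi=-2\Omega_0\int_K\Psi .
\]
So $v=-\Psi/\Omega_0$ gives equality in (A), and $K$ is a disk. By \eqref{center} its center is the origin, so $\Psi$ is radial. The definition of $t$ now shows that $\Psi=0$ on the unit circle. Hence $K=B_1$.

Next we compute the torque of $g_s$. We have
\[
\int z\times f(z-z_0)=z_0\times F+O(W)=4\pi d+o(d).
\]
Since $z\times u=x\cdot\nabla\psi$ and $K=B_1$, we also have
\[
\frac2d\int\varrho(\psi-t)\,z\times u=\frac4d\int\varrho(\tau)\,\big|\{\psi<t+\tau\}\big|\,d\tau=4\pi d+o(d).
\]
By the second identity in \eqref{flux}, the torque equals $2\pi d(2A-w_0(0))$. Therefore $A\to1$. Finally $\int_D\om=0$ gives $\Gamma/d\to2\pi$, so $\Omega_0=2$. In particular
\begin{equation}\label{weak}
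u(dz)\to iz\min\{1,|z|^{-2}\}\qquad\text{in }L^2_{\rm loc}(\R^2).
\end{equation}

\medskip\noindent\emph{Step 5: pointwise convergence.}
For $|z|\ge R/2$, \eqref{phi} and Step~2 give
\[
|u-V|\lesssim\frac dR\big(|A-1|(1-r)+\delta L^{3/2}(X+\alpha)\big)=o(m).
\]
For $5d\le|z|\le R/2$, formula \eqref{BS} and the weak convergence of $d\,\oi(d\,\cdot)$ to $2\cdot\mathbf 1_{B_1}$ give $u-V=o(d/|z|)=o(m)$ uniformly. In $B_{3d/4}$ we have $|\om|\lesssim1/d$, so the convergence in \eqref{weak} is uniform on $B_{1/2}$.

It remains to treat $d/2\le|z|\le5d$. For $|z|\le6d$ put $\ell(z)=W+|z-z_0|$. If $B_{2c\ell}(z)$ meets the support of $f(\cdot-z_0)$, then $\ell\lesssim W$. So in all cases the integral of $|g_s|^2$ over this disk is $O(1/\ell)$. Test \eqref{vort} with $\om$ times the square of a cut-off function, and use \eqref{energy}. This gives
\[
\int_{B_{c\ell(z)}(z)}|\nabla\om|^2\lesssim\frac1{\ell(z)} .
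\]
Summing over dyadic values of $\ell$, we see that $\nabla\om$ is bounded in $L^{3/2}\cap L^2(B_{6d})$. If $\ell(z)\to\infty$, then also $\nabla\om(z+\cdot)\to0$ in $L^2_{\rm loc}$. By \eqref{O1} and \eqref{weak}, Lemma~\ref{point} applies in $B_{d/10}(z)$, with $e$ the limiting direction of $V(z)$. It gives $u(z)-V(z)\to0$. Since $m\ge\eta/6$ here, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $E$ be the space of pairs $(u,b)$, where $b\in\C$ and $u\in H^5(D)\cap H_0^1(D)$ is divergence-free. Let $\mathcal S$ be the solution operator of the Stokes problem in $D$ with zero boundary values. The solutions of $(P_s)$ are the fixed points of
\[
\mathcal T_s(u,b)=\Big(\mathcal S(g_s-u\cdot\nabla u),\ b+\int_D\chi(|z-b|/d)(z-b)\,\om\,dx\Big).
\]
Let $\cO\subset E$ be the bounded open set where \eqref{O1}--\eqref{O3} hold strictly and $\|u\|_{H^5}<M(d)$. We take $M(d)$ so large that, by elliptic regularity, the last inequality holds for all fixed points satisfying \eqref{O1} of the homotopies considered here. The family $\mathcal T_s$ is a compact homotopy on $\overline\cO$.

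There is $W_0$ such that $\mathcal T_s$ has no fixed point on $\partial\cO$ if $W\ge W_0$ and $d\ge W_0W$. Otherwise we would find a sequence of such fixed points with $W\to\infty$ and $d/W\to\infty$, contrary to Lemma~\ref{improve}. So the degree of $I-\mathcal T_s$ in $\cO$ does not depend on $s$.

The set $\cO$ is invariant under rotations about the origin, and $\mathcal T_2$ commutes with them. By (C) we may compute the degree among pairs with $b=0$ and $u$ a circular flow. For these $u\cdot\nabla u$ is a gradient, and $\mathcal T_2u=\mathcal Sg_2$. Deform $g_2$ linearly into the fixed force $g_*=\frac2d\varrho(|z|-d)\,ie^{i\vt}$. For circular $u$ in $\overline\cO$, each force in this deformation is azimuthal, non-negative and supported in $\big||z|-d\big|\le C$, and its integral along a ray is $2/d$. The vorticity of the corresponding Stokes flow therefore decreases by $2/d$ across this annulus and is constant on either side. So the flow is $V+O(1/d)$ for $|z|\le d+C$, and a constant multiple $(1+O(1/d))V$ outside. It lies in $\cO$ if $W_0$ is large. Hence the deformation is admissible, and it ends at a constant map with value in $\cO$. The degree is one.

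It follows that $(P_0)$ has a solution in $\cO$ for every $W\ge W_0$ and $d\ge W_0W$. Fix $W$, let $d=d_j\to\infty$ rapidly, and pass to the variable $x=z-z_0$. We obtain solutions $u_j$ of \eqref{approx} with $u_\infty=0$ in increasing disks $B_{R_j}(x_j)$, where
\[
|x_j|=|z_0|=(1+o(1))R_j^{4/5}.
\]
They satisfy \eqref{energy}. By interior regularity, a subsequence converges in $C^\infty_{\rm loc}$ to a solution $u$ of \eqref{nse} in $\R^2$.

Let $y_k$ be any sequence with $|y_k|\to\infty$. Choose $j=j(k)$ so large that $|y_k|/d_j\to0$ and $u_j(y_k)-u(y_k)\to0$. Then $V(z_0+y_k)\to i$, and Lemma~\ref{improve} gives $u_j(y_k)\to i$. Hence $u(y_k)\to i=u_*$, which proves \eqref{wrong}.
\end{proof}

\begin{Remark}\label{last}
The displacement of the centers is essential for our construction. In concentric disks the torque of $f$ about the center stays bounded, whereas \eqref{V} transmits the torque $4\pi d$ to the wall. By \eqref{flux}, the wall layer would then have to cancel the mean shear of the vortex, and it could not be treated as a small perturbation. We do not know whether such a layer exists. The theorem also leaves open whether other solutions of \eqref{approx} converge to a flow vanishing at infinity, and it makes no claim about the flow past an obstacle. It does show that an argument which identifies the velocity at infinity for general $f$ must either select among the approximate solutions or use the precise position of the invading domains.
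\end{Remark}

\end{document}
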